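\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\FS}{\mathrm{FS}}
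\newcommand{\MA}{\mathrm{MA}}

\begin{document}

\title[Strict positivity of the Weil--Petersson current]
{Strict positivity of the Weil--Petersson current on the K-moduli space of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the CM line bundle on the K-moduli space of $\QQ$-Fano varieties carries a
canonical continuous Hermitian metric, and that its curvature, the Weil--Petersson current,
dominates a K\"ahler form on the whole moduli space. No assumption is made on smoothability,
singularities or automorphisms. Li, Wang and Xu had obtained continuity and semipositivity
on the smoothable components. The ampleness of the CM line bundle is recovered as a consequence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A moduli space of polarized varieties with canonical metrics is expected to have a canonical
K\"ahler structure of its own. For smooth families this is classical: Fujiki and Schumacher
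\cite{FS90} proved that the Weil--Petersson form is K\"ahler and is the curvature of a
determinant line bundle. This bundle is the CM line bundle of Tian \cite{Tia97}, which also
makes sense for singular families. It is much less clear what becomes of the metric at the
boundary of a compactified moduli space. In the canonically polarized case, Song, Sturm and
Wang \cite{SSW20} showed that the Weil--Petersson form extends as a positive current with
continuous potentials.

For Fano varieties the basic result is due to Li, Wang and Xu \cite[Theorem 1.1]{LWX18}. On the
proper moduli space of \emph{smoothable} K\"ahler--Einstein Fano varieties, they constructed a
continuous metric on the CM line bundle whose curvature is a \emph{semipositive} current. This
current is a K\"ahler form on a dense open set, and they deduced that the moduli space of smooth
K\"ahler--Einstein Fano manifolds is quasi-projective. In \cite[\S 6.2]{LWX18} they pointed out
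that strict positivity along the boundary was the missing step towards projectivity, and
verified it generically on the strata parametrizing orbifolds.

The algebraic side of the picture has since been completed. K-polystable $\QQ$-Fano varieties
of dimension $n$ and volume $V$, smoothable or not, are parametrized by a proper good moduli
space $M=M_{n,V}$; see \cite{Xu25} for the construction and its history. By the work of
Codogni--Patakfalvi \cite{CP21}, Xu--Zhuang \cite{XZ20} and Liu--Xu--Zhuang \cite{LXZ22}, the CM
$\QQ$-line bundle $\Lambda_{\CM}$ on $M$ is ample. These proofs are algebraic, and do not
control the canonical metric. On the analytic side, Pan and Trusiani \cite{PT23} proved that
singular K\"ahler--Einstein metrics vary continuously in one-parameter families whose central
fibre has discrete automorphism group. Recently Guo, Song and Sturm \cite{GSS26} obtained the
partial $C^0$-estimate without smoothability. To our knowledge, continuity of the canonical
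metric on all of $M$ has not been established, and a lower bound for its curvature by a K\"ahler
form has not been established even on the smoothable components. We prove both.

The fibre of the CM line bundle at a $\QQ$-Fano variety $X$ is the dual of the Deligne pairing
$\langle -K_X\rangle^{n+1}$. A bounded plurisubharmonic (psh) metric $\phi$ on $-K_X$ induces a
norm $\|\cdot\|_\phi$ on this line and a measure $e^{-\phi}$ on $X$. Put
\begin{equation}\label{eq:h}
\|\cdot\|_h=\sup\Big\{\|\cdot\|_\phi\ :\ \int_Xe^{-\phi}=1\Big\}.
\end{equation}
If $X$ is K-polystable, the supremum is attained at the K\"ahler--Einstein metric. So on the
smoothable components $h$ is a constant multiple of the metric $h_{\rm DP}$ of \cite{LWX18}.
We give $M$ its reduced structure.

\begin{thm}\label{main}
Let $M$ be the K-moduli space of $\QQ$-Fano varieties of dimension $n$ and volume $V$.
\begin{enumerate}
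\item Formula \eqref{eq:h}, applied to any K-semistable representative of a point of $M$,
defines a continuous Hermitian metric $h$ on $\Lambda_{\CM}$.
\item The curvature $\omega_{\WP}$ of $h$ is a K\"ahler current. That is, for every K\"ahler
form $\omega_M$ on $M$ there is a constant $c>0$ such that
\[
\omega_{\WP}\ \ge\ c\,\omega_M\qquad\text{on all of } M .
\]
\end{enumerate}
\end{thm}

The inequality is meant at the level of local potentials (Definition \ref{def:kahler}), so it
can be restricted to any subvariety. It is new already for smooth families, where it says that
the classical Weil--Petersson metric does not degenerate, relative to $\omega_M$, as the fibres
become singular.

\begin{cor}\label{cor}
With $\omega_M$ and $c$ as above, the following hold.
\begin{enumerate}
\item The restriction of $\omega_{\WP}$ to every subvariety of $M$ is a K\"ahler current with
continuous potentials, whatever the singularities of the varieties it parametrizes.
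\item For every family of Fano manifolds of dimension $n$ and volume $V$ with smoothly varying
K\"ahler--Einstein metrics, and with moduli map $\varphi$, the classical Weil--Petersson form,
normalized as in \cite{LWX18}, is at least $c\,\varphi^*\omega_M$.
\item $\Lambda_{\CM}$ is ample.
\end{enumerate}
\end{cor}

Part (3) is the theorem of \cite{XZ20,LXZ22}. We use the existence of $M$ and the
Yau--Tian--Donaldson correspondence, but not that theorem, so this completes the analytic
approach to projectivity proposed in \cite{LWX18}. We do not treat pairs with a boundary
divisor, and we obtain no modulus of continuity for $h$.

The local potential of $h$ is a multiple of the infimum $\mu$ of the Ding functional, viewed as
a metric on the CM line bundle as in Berman's work \cite{Ber16}. We never differentiate a
singular K\"ahler--Einstein metric in a family, and we use no Gromov--Hausdorff convergence.
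First, we approximate $\mu$ over a disc by the Ding functional of a smooth psh metric on the
total space. This uses a Perron envelope, in the spirit of Kiselman's minimum principle
\cite{Kis78}; envelopes with canonical boundary values also appear in \cite{LPWZ26}. Second, we
show that near-minimizers of the Ding functional can be embedded in a fixed compact part of the
parameter space, with potentials bounded from above. This gives continuity. The argument
combines a compactness theorem modelled on \cite{PT23} with a connectedness argument related to
the intermediate value argument of \cite{LWX19}. Third, we exploit the fact that Berndtsson's
curvature formula \cite{Bo09,Bo11} holds for an \emph{arbitrary} auxiliary K\"ahler form.
Choosing the Fubini--Study form of the good embedding, we bound the curvature from below by a
Fubini--Study norm of the Kodaira--Spencer class. Finally, by restricting to complete
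intersection curves, which avoid the singularities, we show that this norm controls the
derivative of every holomorphic function on $M$.

The paper is arranged as follows. Section \ref{s:prelim} collects the known results that we use.
Section \ref{s:compact} proves the compactness theorem, and Section \ref{s:curves} studies the
Ding functional over curves. In Section \ref{s:descend} we descend the metric to $M$ and prove
its continuity. Strict positivity is proved in Section \ref{s:strict}. An integrability lemma
is deferred to the Appendix.

\section{Preliminaries}\label{s:prelim}

We assume $n\ge2$, since $M$ is a point when $n=1$. We write
$dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$.

\subsection{Plurisubharmonic functions on complex spaces}
A function on a reduced complex space is called smooth, psh or strictly psh if it is locally the
restriction of such a function under an embedding into some $\CC^k$. By \cite[Theorem 5.3.1]{FN80},
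plurisubharmonicity of an upper semicontinuous function can be tested on holomorphic discs.

\begin{lem}\label{lem:ext}
A continuous function which is psh outside a nowhere dense analytic subset is psh.
\end{lem}
\begin{proof}
Its pull-back to a resolution is psh by the Riemann extension theorem. Every disc lifts to the
resolution, locally and after a ramified cover.
\end{proof}

\begin{defn}\label{def:kahler}
A current with continuous local potentials $\mu$ is a \emph{K\"ahler current} if every point
has a neighbourhood with a holomorphic embedding $f$ into some $\CC^k$, such that
$\mu-c|f|^2$ is psh there for some $c>0$.
\end{defn}

On a compact space with a K\"ahler form $\omega_M$, this means that there is a $c>0$ such that
$\mu-c\varrho$ is psh for all local potentials $\varrho$ of $\omega_M$.

\subsection{The K-moduli space}
We refer to \cite[Chapters 7 and 8]{Xu25} and work on one connected component of $M$. Fix $r$
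such that $-rK_X$ is a very ample Cartier divisor, with $N+1$ independent sections, for all the
K-semistable varieties $X$ in question. Let $Z$ be the reduced scheme of finite type
parametrizing such an $X$ together with a basis $(s_0,\dots,s_N)$ of $H^0(X,-rK_X)$. It carries
an action of $G=GL_{N+1}(\CC)$ and a flat universal family
\[
\pi:\cX\subset\PP^N\times Z\longrightarrow Z,\qquad -rK_{\cX/Z}=\cO(1),
\]
with fibres $X_z$. The quotient $Z/\CC^*$ is a locally closed subscheme of a Hilbert scheme, and
there is a good quotient $q:Z\to M$. We need two of its properties.

\begin{itemize}
\item[(M1)] Each fibre of $q$ contains exactly one K-polystable orbit. For every $z\in Z$ there
is a morphism $\mathbb A^1\to Z$ which maps $\mathbb A^1\setminus\{0\}$ into $Gz$ and maps $0$
to a K-polystable point \cite{LWX21}.
\item[(M2)] If $z_0$ is K-polystable and $q(z_i)\to q(z_0)$, then $g_iz_i\to z_0$ for suitable
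$g_i\in G$.
\end{itemize}

To see (M2), let $O$ be an open neighbourhood of $z_0$ in the classical topology. The closed
invariant set $Z\setminus GO$ does not meet the fibre through $z_0$, by (M1). Its image in $M$
is closed by Neeman's theorem \cite[\S1]{Nee85}, so $z_i\in GO$ for large $i$.

\subsection{The Ding functional and the CM line bundle}
We write metrics additively, and set
\[
\phi_z=\frac1r\log\sum_j|s_j|^2,\qquad \Omega_z=e^{-\phi_z},\qquad \omega=\frac1r\omega_{\FS}.
\]
Thus $\phi_z$ is a metric on $-K_{X_z}$ with curvature $\omega$, and the measure $\Omega_z$ is
finite because $X_z$ is klt. The psh metrics on $-K_{X_z}$ are the $\phi_z+u$ with $u$ an
$\omega$-psh function. For bounded $u$ let
\[
E_z(u)=\frac1{(n+1)V}\sum_{j=0}^n\int_{X_z}u\,(\omega+dd^cu)^j\wedge\omega^{n-j}.
\]
The energy $E_z$ is increasing, and extends by decreasing limits to all $\omega$-psh functions.
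Let $\cH$ be the set of smooth strictly $\omega$-psh functions on $\PP^N$. By \cite{CGZ13}, every
$\omega$-psh function on a subvariety of $\PP^N$ is a decreasing limit of restrictions of
functions in $\cH$.

The CM line bundle on $Z$ is $\lambda_{\CM}=-\langle-K_{\cX/Z}\rangle^{n+1}$. For some $k>0$ its
$k$-th power descends to a line bundle $\Lambda_{\CM}^{k}$ on $M$ \cite{LWX18,CP21,Xu25}. From
now on we fix an open set $U\subset M$ and a holomorphic frame $\ell$ of $\Lambda_{\CM}^k$ on
$U$. For $X$ lying over $U$ and a bounded psh metric $\phi$ on $-K_X$ put
\[
\cE(\phi)=\frac{\log\|\ell\|^2_\phi}{k(n+1)V},\qquad
\cL(\phi)=-\log\int_Xe^{-\phi},\qquad \cD(\phi)=\cL(\phi)-\cE(\phi).
\]
These numbers depend only on the isomorphism class of $(X,\phi)$, and $\cD$ is unchanged when a
constant is added to $\phi$. We call $\phi$ \emph{normalized} if $\cL(\phi)=0$. We use the
following properties of Deligne's metric \cite{Del87,Mor99}, recalled in \cite[\S4.1]{LWX18}.
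It is compatible with base change, and
\[
\cE(\phi_z+u)=\cE(\phi_z)+E_z(u).
\]
The function $z\mapsto\cE(\phi_z)$ is continuous; this can be checked on a resolution of $Z$.
For a smooth metric $\Phi$ on the relative anticanonical bundle of a family over a smooth curve,
$\cE(\Phi_t)$ is continuous in $t$ and
\begin{equation}\label{eq:deligne}
(n+1)V\,dd^c\cE(\Phi_t)=\pi_*(dd^c\Phi)^{n+1}.
\end{equation}

So $\cD$ is the Ding functional, with its additive constant fixed by $\ell$. It extends to
metrics of finite energy, and by decreasing approximation its infimum over these equals
\begin{equation}\label{eq:mu}
\mu(z):=\inf_{v\in\cH}\cD(\phi_z+v)\in[-\infty,\infty).
\end{equation}
The function $\mu$ on $q^{-1}(U)$ is $G$-invariant, and \eqref{eq:h} reads
$\|\ell\|_h^2=e^{-k(n+1)V\mu}$. Hence we must show that $\mu$ descends to a continuous function
on $U$, and that $\omega_{\WP}=(n+1)V\,dd^c\mu$ is a K\"ahler current.

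We use the following facts on a $\QQ$-Fano variety $X$.
\begin{itemize}
\item[(D1)] The finite energy minimizers of $\cD$ are exactly the K\"ahler--Einstein metrics.
They are bounded, and unique up to automorphisms and additive constants \cite{Bo15,BBEGZ19}.
They exist if and only if $X$ is K-polystable \cite{Ber16,Li22,LXZ22}.
\item[(D2)] Two bounded psh metrics are joined by a geodesic of bounded psh metrics, which is
Lipschitz for the supremum norm, and along which $\cD$ is convex \cite{Bo15,BBEGZ19}.
\end{itemize}

\section{Compactness of potentials in families}\label{s:compact}

Fix $z_0\in Z$ and a linear projection $p:\PP^N\dashrightarrow\PP^n$ whose centre misses
$X_{z_0}$. For $z$ in a Zariski neighbourhood of $z_0$, the map $p:X_z\to\PP^n$ is finite. Define
a function $J$ on $\cX$ over this neighbourhood by
\[
p^*\omega_{\FS}^n=J\,\Omega_z .
\]
The $r$-th power of the Jacobian determinant of $p$ is a section of the line bundle
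$rK_{\cX/Z}-rp^*K_{\PP^n}$, and $J^r$ is its squared norm for a smooth metric. We denote the
divisor of this section by $rR$. It contains no fibre. By purity of the branch locus, $p$ is
\'etale on the fibres wherever $J>0$. In particular $\pi$ is smooth outside $R$.

\begin{lem}\label{lem:int}
There are $\ep,C>0$ such that $\int_{X_z}J^{-\ep}\,\Omega_z\le C$ for all $z$ near $z_0$.
\end{lem}

The proof is in the Appendix. Near a point of $X_{z_0}^{\reg}$ the family is a product, so it
makes sense to say that functions on nearby fibres converge in $L^1_{\loc}(X_{z_0}^{\reg})$. Over
a one-dimensional base, the next result is essentially due to Pan and Trusiani \cite{PT23}. We
need it over the base $Z$, which may be very singular, so we give a proof.

\begin{prop}\label{prop:compact}
Let $z_i\to z_0$, and let $u_i$ be $\omega$-psh functions on $X_{z_i}$ such that the sequence
$\sup u_i$ is bounded. After passing to a subsequence, $u_i$ converges in
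$L^1_{\loc}(X_{z_0}^{\reg})$ to an $\omega$-psh function $u$ on $X_{z_0}$, and:
\begin{enumerate}
\item $\sup u_i\to\sup u$ and $\limsup E_{z_i}(u_i)\le E_{z_0}(u)$.
\item If each $u_i$ is bounded and $\inf_iE_{z_i}(u_i)>-\infty$, then for all $\gamma\ge0$ and
all continuous functions $b$ on $\PP^N$,
\[
\int_{X_{z_i}}b\,e^{-\gamma u_i}\,\Omega_{z_i}\longrightarrow
\int_{X_{z_0}}b\,e^{-\gamma u}\,\Omega_{z_0}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Since $X_{z_0}^{\reg}$ is connected, a subsequence either converges in $L^1_{\loc}$ to an
$\omega$-psh function $u$, or tends to $u\equiv-\infty$ locally uniformly. As $X_{z_0}$ is normal
and $u$ is bounded above, $u$ extends to $X_{z_0}$. In both cases we claim that
\begin{equation}\label{eq:hartogs}
\limsup u_i(x_i)\le u(x)\qquad\text{whenever } x_i\in X_{z_i},\ x_i\to x.
\end{equation}
For $x\in X_{z_0}^{\reg}$ this is Hartogs' lemma. Let $x$ be singular, and work in an affine
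chart where $\omega=dd^c\varrho$. A general affine subspace $P$ of codimension $n-1$ through $x$
meets $X_{z_0}^{\sing}$ only at $x$. Let $P_i$ be its translate through $x_i$, and let $O$ be a
small ball centred at $x$. All components of $X_{z_i}\cap P_i$ have positive dimension, so the
maximum principle gives
\[
(u_i+\varrho)(x_i)\le\max_{X_{z_i}\cap P_i\cap\partial O}(u_i+\varrho).
\]
The sets on the right accumulate only on $X_{z_0}\cap P\cap\partial O\subset X_{z_0}^{\reg}$, where
\eqref{eq:hartogs} is known. Shrinking $O$ and using upper semicontinuity of $u$ proves the claim.

It follows that $u\not\equiv-\infty$ and $\sup u_i\to\sup u$. If $v\in\cH$ and $v>u$ on $X_{z_0}$,
then \eqref{eq:hartogs} gives $u_i\le v$ for large $i$. Hence
$\limsup E_{z_i}(u_i)\le\lim E_{z_i}(v)=E_{z_0}(v)$, because the currents of integration $[X_z]$
vary continuously. Letting $v$ decrease to $u$ proves (1).

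For (2), we first show that there are $\alpha,C>0$ such that
\begin{equation}\label{eq:skoda}
\int_{X_z}e^{-\alpha(v-\sup v)}\,\Omega_z\le C
\end{equation}
for all $z$ near $z_0$ and all $\omega$-psh $v$ on $X_z$. Let $\sup v=0$. Adding a fixed smooth
function, defined near $X_{z_0}$ in $\PP^N$, turns $v$ into a $\frac1rp^*\omega_{\FS}$-psh
function $v'\le0$. Its sum $w$ over the fibres of $p$ is $\frac{\deg p}{r}\omega_{\FS}$-psh on
$\PP^n$, and $w\circ p\le v'$ almost everywhere. Moreover $\sup w$ is bounded below uniformly in
$z$ and $v$. Otherwise we would contradict the $L^1_{\loc}$ compactness just proved, over a ball
on which $p$ is \'etale. Skoda's uniform integrability theorem on $\PP^n$ now bounds
$\int e^{-\alpha'v'}J\,\Omega_z$ for some $\alpha'>0$. H\"older's inequality and Lemma
\ref{lem:int} give \eqref{eq:skoda} with $\alpha=\alpha'\ep/(1+\ep)$.

Next we raise the exponent, by an envelope argument from \cite{DGL21}. We may assume
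$\sup u_i=0$. For $\beta\ge1$ let $v_i$ be the largest $\omega$-psh function below $\beta u_i$,
and write $\MA(v)=V^{-1}(\omega+dd^cv)^n$. The measure $\MA(v_i)$ is carried by the set
$\{v_i=\beta u_i\}$. Since $v_i/\beta\le u_i$, on that set we have
$\beta^{-n}\MA(v_i)\le\MA(v_i/\beta)\le\MA(u_i)$; see \cite{GLZ19} for both facts. Therefore
\[
-\sup v_i\le\int(-v_i)\,\MA(v_i)\le\beta^{n+1}\int(-u_i)\,\MA(u_i)
\le-(n+1)\beta^{n+1}E_{z_i}(u_i).
\]
By \eqref{eq:skoda}, the integrals
$\int e^{-\alpha\beta u_i}\Omega_{z_i}\le\int e^{-\alpha v_i}\Omega_{z_i}$ are bounded. So
$\int e^{-2\gamma u_i}\Omega_{z_i}$ is bounded for every $\gamma$, and by Fatou's lemma the same
bound holds for $u$.

The set $\{J\ge\delta\}$ lies in the smooth locus of $\pi$ and is proper over the base. The
convergence in (2) holds after multiplying by a continuous cut-off supported there, by
convergence in measure and the $L^2$ bound. By Lemma \ref{lem:int}, the set $\{J\le2\delta\}$ has
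$\Omega_z$-measure $O(\delta^{\ep})$. By the Cauchy--Schwarz inequality it contributes
$O(\delta^{\ep/2})$, uniformly in $i$. Let $\delta\to0$.
\end{proof}

Taking $u_i=0$, we see that $\cL$ is continuous along continuous families of continuous metrics.
In particular each function $z\mapsto\cD(\phi_z+v)$ in \eqref{eq:mu} is continuous, and
\emph{$\mu$ is upper semicontinuous}.

\section{The Ding functional over a curve}\label{s:curves}

In this section $S$ is a smooth connected algebraic curve with a morphism $t\mapsto z(t)$ to $Z$,
and $\pi:\cX\to S$ denotes the induced family. Its total space is normal. We write $X_t$ for
$X_{z(t)}$.

\subsection{A lower bound for the curvature}
Given a local coordinate $t$, a \emph{lift} of $\partial_t$ along $X_t^{\reg}$ is a section $W$ of
$T\cX$ over $X_t^{\reg}$ such that $d\pi(W)=\partial_t$ and both $W$ and $\db W$ are locally $L^2$.
Here $\db$ is taken along the fibre, so $\db W$ is a $(0,1)$-form with values in $TX_t^{\reg}$.
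We can write $W=\partial_t+w$, where $w$ is a section of $T\PP^N$ along $X_t^{\reg}$.

We recall Berndtsson's formula \cite[\S4]{Bo09}, in the form of \cite[Lemma 2.1]{Bo11} and the
identity following it. Let $\pi_Y:Y\to\Delta$ be a smooth proper map to a disc, let $\varpi$ be
any K\"ahler form on $Y$, and let $A$ be a line bundle with a smooth semipositive metric $\Phi$.
Give $\cF=\pi_{Y*}(K_{Y/\Delta}+A)$ its $L^2$ metric, with curvature $\Theta$. Let $\sigma$ be a
holomorphic section of $\cF$ and let $t\in\Delta$. Then there is a smooth $A$-valued $(n,0)$-form
$\mathbf u$ on $Y$ which restricts to $\sigma$ on the fibres, with $\db\mathbf u=dt\wedge\eta$,
such that at $t$
\begin{equation}\label{eq:bo}
\langle\Theta\sigma,\sigma\rangle=
\frac{\pi_{Y*}\big(c_n\sqrt{-1}\partial\db\Phi\wedge\mathbf u\wedge\bar{\mathbf u}\,e^{-\Phi}\big)}
{\sqrt{-1}\,dt\wedge d\bar t}+\|\eta\|^2_{\varpi}.
\end{equation}
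Here $c_n=(\sqrt{-1})^{n^2}$, and the last term is the $L^2$ norm on $Y_t$.

\begin{prop}\label{prop:curv}
There is a finite set $F\subset S$ with the following property. Let $\Phi$ be a smooth strictly
psh metric on $-K_{\cX/S}$ over a coordinate disc. Then $l(t)=\cL(\Phi_t)$ is continuous,
subharmonic, and smooth outside $F$. For every $t\notin F$ and every K\"ahler form $\omega'$ on
$\PP^N$, there is a lift $W$ of $\partial_t$ along $X_t^{\reg}$ such that
\begin{equation}\label{eq:curv}
\int_{X_t^{\reg}}|\db W|^2_{\omega'}\,e^{-\Phi_t}\ \le\
\frac{\partial^2l}{\partial t\,\partial\bar t}\int_{X_t}e^{-\Phi_t}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a smooth cover.} Let $\vartheta$ be a rational relative $n$-form on $\cX$, with
divisor $K_{\cX/S}$. Choose local equations of $rK_{\cX/S}$ on a finite open cover, and adjoin
their $r$-th roots to the function field of $\cX$. Normalizing and resolving, we obtain a
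projective generically finite morphism $\nu:Y\to\cX$, with $Y$ smooth, such that
$A=-\nu^*K_{\cX/S}$ is an integral divisor. The metric $\Phi$ induces a smooth semipositive metric
on $A$. The form $\nu^*\vartheta$ gives a rational section $\sigma$ of $K_{Y/S}+A$ which satisfies
\[
|\sigma|^2e^{-\Phi}=\nu^*(e^{-\Phi_t})\qquad\text{on } Y_t .
\]
Choose $F$ so that, outside $F$, the map $Y\to S$ is smooth and $\nu$ is generically \'etale on
each component of each fibre. Then $\sigma$ is generically finite and nonzero on each such
component. It is square integrable, since $X_t$ is klt. Hence it is holomorphic over
$S\setminus F$, and $\|\sigma\|^2=\deg\nu\cdot e^{-l}$. In particular $l$ is smooth outside $F$.

\emph{Step 2: $\sigma$ spans an orthogonal direct summand of $\cF$.} For $s\in\cF_t$, the trace
$\tau(s)=\operatorname{Tr}_\nu(s/\sigma)$ is a rational function on $X_t$, square integrable for
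$e^{-\Phi_t}$. It is therefore holomorphic on $X_t^{\reg}$, and constant by normality. Evaluating
along a local section of $\pi$ shows that $\tau$ is a holomorphic linear form on $\cF$. Since
$\langle s,\sigma\rangle=\tau(s)e^{-l}$, the splitting $\cF=\cO\sigma\oplus\ker\tau$ is both
holomorphic and orthogonal. Consequently
\[
\langle\Theta\sigma,\sigma\rangle=l_{t\bar t}\,\|\sigma\|^2 .
\]

\emph{Step 3: the lift.} Fix $t\notin F$. Let $X^\circ\subset X_t^{\reg}$ be a dense Zariski open
set over which $\nu$ is a finite \'etale cover, and put $Y^\circ=\nu^{-1}(X^\circ)$. Apply
\eqref{eq:bo}, on each connected component of $Y$ over a small disc, with
$\varpi_\delta=\nu^*\omega'+\delta\varpi$. Here $\varpi$ is a fixed K\"ahler form on $Y$ and
$\delta>0$. On $Y^\circ$ the section $\sigma$ does not vanish, so
$\mathbf u=W_\delta\lrcorner(dt\wedge\mathbf u)$ for a unique smooth lift $W_\delta$ of
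$\partial_t$, and $\eta=\pm\db W_\delta\lrcorner\sigma$ on the fibre. Formula \eqref{eq:bo} becomes
\begin{equation}\label{eq:bo2}
l_{t\bar t}\,\|\sigma\|^2=\int_{Y^\circ}
\Big(\partial\db\Phi(W_\delta,\overline{W}_\delta)+|\db W_\delta|^2_{\varpi_\delta}\Big)\,
\nu^*(e^{-\Phi_t}).
\end{equation}
Thus $l_{t\bar t}\ge0$ outside $F$. As $l$ is continuous, it is subharmonic.

Since $\Phi$ is strictly psh, the first term in \eqref{eq:bo2} bounds the $L^2$ norm of
$d\nu(W_\delta)$, as a section of $\nu^*T(\PP^N\times S)$, independently of $\delta$. This bound
depends on $\Phi$, but we use it only to extract a weak limit $W_0$ as $\delta\to0$. On compact
subsets of $Y^\circ$ we have $\varpi_\delta\to\nu^*\omega'$ uniformly. By weak lower
semicontinuity,
\[
\int_{Y^\circ}|\db W_0|^2_{\nu^*\omega'}\,\nu^*(e^{-\Phi_t})\le l_{t\bar t}\,\|\sigma\|^2 .
\]
Let $W$ be the average of $W_0$ over the sheets of $Y^\circ\to X^\circ$. By convexity, $W$ is
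square integrable and satisfies \eqref{eq:curv} with $X^\circ$ in place of $X_t^{\reg}$. Finally, a
$\db$-equation between $L^2_{\loc}$ forms extends across a proper analytic subset
\cite[VIII, Lemma 7.3]{Dem}. So $W$ is a lift along all of $X_t^{\reg}$.
\end{proof}

\subsection{Approximating the infimum over a disc}
By a \emph{small disc} in $S$ we mean a set $\Delta=\{|t|<1\}$, where $t$ identifies an open
subset of $S$ lying over $U$ with $\{|t|<3\}$.

\begin{lem}\label{lem:disc}
Let $\Delta$ be a small disc. Let $H$ be continuous on $\overline\Delta$ and harmonic in $\Delta$,
with $\mu(z(t))<H(t)$ on $\partial\Delta$. Given $0<\rho<1$ and $\delta>0$, there are a smooth
strictly psh metric $\Phi$ on $-K_{\cX/S}$ over $\Delta$ and a harmonic function $e$ on $\Delta$
such that
\[
\cD(\Phi_t)<H(t)\quad\text{and}\quad|\cE(\Phi_t)-e(t)|<\delta\qquad\text{for }|t|\le\rho .
\]
\end{lem}

\begin{proof}
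\emph{Step 1: boundary values.} By upper semicontinuity, $\mu<H-\delta'$ on $\partial\Delta$ for
some $\delta'>0$. Cover $\partial\Delta$ by finitely many arcs, on each of which a fixed $v_a\in\cH$
satisfies $\cD(\phi_{z(t)}+v_a)<H(t)-\delta'$. Interpolating linearly between the $v_a$ on very
short arcs gives a smooth family $\psi_t\in\cH$, $t\in\partial\Delta$. The continuous function
\[
d(t)=\cD(\phi_{z(t)}+\psi_t)
\]
has an upper bound independent of the length of the short arcs. If they are short enough, the
Poisson integral of $d$ is therefore less than $H$ on $\{|t|\le\rho\}$.

\emph{Step 2: the envelope.} Let $\overline S$ be the smooth completion of $S$. Put
$\underline\psi=\kappa(|t|)\,\psi_{t/|t|}+\chi$ on $\PP^N\times\overline S$. Here $0\le\kappa\le1$
is a cut-off supported in $(1/2,3/2)$ with $\kappa(1)=1$, and $\chi$ is a smooth function on
$\overline S$ equal to $C(|t|^2-1)$ for $|t|\le2$. For large $C$ we have
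$\omega+dd^c\underline\psi>0$ over $\{|t|\le2\}$. Choose a smooth form $\theta\ge0$ on
$\overline S$, of integral degree and vanishing on $\{|t|\le3/2\}$, so large elsewhere that
$\omega+\theta+dd^c\underline\psi>0$ everywhere.

Let $\overline\cX$ be the normalization of the closure of $\cX$ in $\PP^N\times\overline S$, and let
$\cK=\pi^{-1}(\partial\Delta)$. Let $\Psi$ be the upper semicontinuous regularization of the
supremum of all $(\omega+\theta)$-psh functions on $\overline\cX$ which are at most $\psi$ on $\cK$.
The set $\cK$ is not pluripolar. Hence $\Psi$ is bounded and
\begin{equation}\label{eq:hcma}
(\omega+dd^c\Psi)^{n+1}=0\qquad\text{over }\Delta;
\end{equation}
see \cite[\S1]{BB10}, applied on a resolution. Clearly $\Psi\ge\underline\psi$. Near a point of
$\cK$ where $\pi$ is smooth, use product coordinates $(x,t)$. The competitors are uniformly bounded
above, and are subharmonic in $t$ after adding a fixed smooth function. Comparison with the harmonic
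measure of an arc of $\partial\Delta$ gives $\Psi\le\psi$ at that point. So $\Psi=\psi_t$ on
$X_t^{\reg}$ for every $t\in\partial\Delta$.

\emph{Step 3: regularization.} The class of $\omega+\theta$ on $\overline\cX$ is rational and ample.
By \cite{CGZ13}, applied in a projective embedding of $\overline\cX$, there are smooth strictly
$(\omega+\theta)$-psh functions $\Psi_j$ decreasing to $\Psi$. Over $\{|t|<3/2\}$ the metrics
$\Phi_j=\phi_{z(t)}+\Psi_j$ are smooth and strictly psh. The functions
\[
e_j(t)=\cE(\Phi_{j,t}),\qquad l_j(t)=\cL(\Phi_{j,t})
\]
are continuous and subharmonic, by \eqref{eq:deligne} and Proposition \ref{prop:curv}. They decrease
to the subharmonic functions $e(t)=\cE(\phi_{z(t)}+\Psi)$ and $l(t)=\cL(\phi_{z(t)}+\Psi)$. By
\eqref{eq:deligne}, \eqref{eq:hcma} and the Bedford--Taylor convergence theorem, $e$ is harmonic in
$\Delta$. By Dini's theorem, $e_j\to e$ uniformly on $\{|t|\le\rho\}$.

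The function $l$ is upper semicontinuous, and equals $\cL(\phi_{z(t)}+\psi_t)$ on $\partial\Delta$.
Also $e(t)\ge\cE(\phi_{z(t)}+\underline\psi)$, and this lower bound is continuous and equals
$\cE(\phi_{z(t)}+\psi_t)$ on $\partial\Delta$. So the subharmonic function $l-e$ has upper boundary
limits at most $d$. By Step 1, $l-e<H$ on $\{|t|\le\rho\}$. The continuous functions $l_j-e$
decrease to $l-e$, so for large $j$ we have $l_j-e_j\le l_j-e<H$ on this compact set. Take
$\Phi=\Phi_j$.
\end{proof}

\section{Descending the metric to the moduli space}\label{s:descend}

The finiteness in the next lemma is known, by a degeneration argument of the same kind, from
\cite{Li17} in the smooth case and \cite{AB24} in general.

\begin{lem}\label{lem:descend}
The function $\mu$ is finite and constant on the fibres of $q$. The induced function on $U$ is
upper semicontinuous.
\end{lem}

\begin{proof}
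Given $z$, take the curve $S=\mathbb A^1$ of (M1). Then $\mu(z(t))=\mu(z)$ for $t\neq0$, so
$\mu(z(0))\ge\mu(z)$ by upper semicontinuity. Lemma \ref{lem:disc}, with $H$ any constant larger
than $\mu(z)$, gives $\mu(z(0))\le\mu(z)$. The value $\mu(z(0))$ is finite by (D1), and depends only
on $q(z)$ by (M1). The last assertion follows from (M2).
\end{proof}

Lower semicontinuity requires control of near-minimizers, which can only hold modulo
automorphisms. We fix this freedom as follows. A normalized bounded psh metric $\phi$ on $-K_X$
defines an inner product $\int_Xs\,\overline{s'}\,e^{-(r+1)\phi}$ on $H^0(X,-rK_X)$. An orthonormal
basis gives a point $z\in Z$ and a function $u=\phi-\phi_z$. We call $(z,u)$ the \emph{gauge} of
$(X,\phi)$. The point $z$ is determined up to the unitary group $\mathrm U(N+1)$, and $u$ does not
depend on its choice. In homogeneous coordinates, the conditions on $(z,u)$ are
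\begin{equation}\label{eq:gauge}
\int_{X_z}e^{-u}\,\Omega_z=1,\qquad
\int_{X_z}\frac{x_a\bar x_b}{|x|^2}\,e^{-(r+1)u}\,\Omega_z=\delta_{ab}.
\end{equation}

Fix $m_0\in U$. Let $X_0$ be its K-polystable representative, $\phi_0$ a normalized
K\"ahler--Einstein metric, and $(z_0,u_0)$ its gauge. Put $\mu_0=\mu(m_0)=\cD(\phi_0)$ and
$C_0=\sup u_0+1$. Fix a compact $\mathrm U(N+1)$-invariant neighbourhood $B\subset q^{-1}(U)$ of $z_0$.
We say that $(X,\phi)$ is \emph{controlled} if its gauge satisfies
\[
z\in B\qquad\text{and}\qquad\sup u\le C_0 .
\]
It is \emph{strictly controlled} if $z$ is an interior point of $B$ and $\sup u<C_0$.

\begin{prop}\label{prop:gauge}
Let $X_i$ be K-semistable, with moduli points $m_i\to m_0$. Let $\phi_i$ be normalized bounded psh
metrics on $-K_{X_i}$ with $\limsup\cD(\phi_i)\le\mu_0$. Then $(X_i,\phi_i)$ is strictly controlled
for large $i$, and $\cD(\phi_i)\to\mu_0$.
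\end{prop}

\begin{proof}
\emph{Step 1: the conclusion holds if every $(X_i,\phi_i)$ is controlled.} It suffices to show that
every subsequence has a further subsequence for which it holds. So we may assume that the gauges
$(z_i,u_i)$ satisfy $z_i\to z\in B$. Then $q(z)=m_0$. Since
\[
\cD(\phi_i)=-\cE(\phi_{z_i})-E_{z_i}(u_i),
\]
the energies $E_{z_i}(u_i)$ are bounded below. As $E_{z_i}(u_i)\le\sup u_i\le C_0$, Proposition
\ref{prop:compact} applies at the point $z$. It gives a limit $u$ of finite energy on $X_z$ which
satisfies \eqref{eq:gauge}, with $\sup u_i\to\sup u$ and
\[
\mu(z)\le\cD(\phi_z+u)\le\liminf\cD(\phi_i)\le\limsup\cD(\phi_i)\le\mu_0 .
\]
By Lemma \ref{lem:descend}, $\mu(z)=\mu_0$. So $\cD(\phi_i)\to\mu_0$, and $\phi_z+u$ minimizes the
Ding functional of $X_z$. By (D1) it is K\"ahler--Einstein and $X_z$ is K-polystable. By (M1) and the
uniqueness in (D1), there is an isomorphism $(X_z,\phi_z+u)\cong(X_0,\phi_0)$. Now \eqref{eq:gauge}
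shows that $z\in\mathrm U(N+1)z_0$ and $\sup u=\sup u_0$. Thus $(X_i,\phi_i)$ is strictly controlled
for large $i$.

\emph{Step 2: there are normalized metrics $\phi_i'$ on $-K_{X_i}$, strictly controlled for large
$i$, with $\cD(\phi_i')\to\mu_0$.} By (M2), $X_i\cong X_{z_i'}$ with $z_i'\to z_0$. Choose $v_j\in\cH$
decreasing to $u_0$ on $X_0$. Consider the value $\cD(\phi_{z_i'}+v_j)$, the supremum of $v_j$ on
$X_{z_i'}$, and the integrals in \eqref{eq:gauge} for $(z_i',v_j)$. As $i\to\infty$, they converge to
the corresponding quantities for $(z_0,v_j)$. As $j\to\infty$, these in turn converge to those for
$(z_0,u_0)$. Let $j=j(i)$ tend to infinity slowly enough, and let $\phi_i'$ be the normalization of
$\phi_{z_i'}+v_{j(i)}$. The normalizing constants tend to zero, and the Gram matrices of the bases
$z_i'$ tend to the identity. So the gauges of $\phi_i'$ can be chosen to have points tending to $z_0$,
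and their potentials have suprema tending to $\sup u_0$.

\emph{Step 3: connectedness.} Let $\phi_i^\tau$, $0\le\tau\le1$, be the geodesic from $\phi_i'$ to
$\phi_i$, normalized by adding a constant for each $\tau$. By (D2),
\[
\cD(\phi_i^\tau)\le\max\{\cD(\phi_i'),\cD(\phi_i)\}\le\mu_0+o(1).
\]
The path is continuous for the supremum norm. Applying the Gram--Schmidt process to a fixed basis, we
get gauges $(z_i^\tau,u_i^\tau)$ such that $z_i^\tau$ and $\sup u_i^\tau$ are continuous in $\tau$.
Suppose that $(X_i,\phi_i)$ fails to be controlled for infinitely many $i$. For such $i$, if large,
there is a time $\tau_i$ at which $(X_i,\phi_i^{\tau_i})$ is controlled but not strictly controlled.
This contradicts Step 1. Hence $(X_i,\phi_i)$ is controlled for large $i$, and Step 1 finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,(1)]
By Lemma \ref{lem:descend} it remains to prove that $\mu$ is lower semicontinuous at $m_0$. If it is
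not, there are $m_i\to m_0$, $\delta>0$ and normalized metrics $\phi_i$ on representatives of $m_i$ with
$\cD(\phi_i)\le\mu_0-\delta$. This contradicts Proposition \ref{prop:gauge}.
\end{proof}

The following is immediate from Proposition \ref{prop:gauge} and the continuity of $\mu$.

\begin{cor}\label{cor:gauge}
There are $\delta_0>0$ and an open neighbourhood $U_0\subset U$ of $m_0$, on which
$\mu<\mu_0+\delta_0/2$, with the following property. If $X$ lies over $U_0$ and $\phi$ is a normalized
bounded psh metric with $\cD(\phi)<\mu_0+\delta_0$, then the gauge point $z$ of $(X,\phi)$ lies in $B$
and
\[
e^{-\phi}\ge e^{-C_0}\,\Omega_z .
\]
\end{cor}

\section{Strict positivity of the Weil--Petersson current}\label{s:strict}

\subsection{Kodaira--Spencer classes and functions on the moduli space}
The constant in the next lemma is uniform, although the singularities and the automorphism groups
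of the fibres may jump.

\begin{lem}\label{lem:KS}
Let $B\subset q^{-1}(U)$ be compact and let $f:U\to\CC^k$ be holomorphic. There is a constant $C_1$ such
that, for every holomorphic germ $t\mapsto z(t)\in Z$ with $z(0)\in B$ and every lift $W$ of $\partial_t$
along $X_{z(0)}^{\reg}$,
\[
\Big|\frac{d}{dt}\Big|_{t=0}f(q(z(t)))\Big|^2\le
C_1\int_{X_{z(0)}^{\reg}}|\db W|_\omega^2\;\Omega_{z(0)} .
\]
\end{lem}

\begin{proof}
It suffices to treat $z=z(0)$ in a neighbourhood of a given point $z_1\in B$. Write $T=T\PP^N$ and
$\fg=H^0(\PP^N,T)$, and let $P_d$ be the space of forms of degree $d$ on $\PP^N$. Fix $d$ so large that
$z\mapsto I_z=H^0(\PP^N,\mathcal I_{X_z}(d))$ embeds the Hilbert scheme into a Grassmannian of subspaces
of $P_d$.

\emph{Step 1: a family of curves.} Let $X=X_{z_1}$. We have $H^1(X,\cO_X)=0$, and $X$ is embedded by a
complete linear system. So the Euler sequence shows that $\fg\to H^0(X,T|_X)$ is surjective. Cut $X$
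successively by general hypersurfaces of sufficiently large degrees $e_1,\dots,e_{n-1}$. Each
intermediate section is normal. By the Enriques--Severi--Zariski lemma \cite[III.7.8]{Har77}, restriction
at each stage is bijective on the sections of $T$ and of $\cO(d)$. We obtain a smooth curve
$\Gamma\subset X^{\reg}$ such that
\begin{equation}\label{eq:ESZ}
\fg\to H^0(\Gamma,T|_\Gamma)\ \text{ is surjective},\qquad
P_d/I_{z_1}\to H^0(\Gamma,\cO(d))\ \text{ is injective}.
\end{equation}
For $b\in\prod_j|\cO(e_j)|$, let $\Gamma_{z,b}$ be the corresponding section of $X_z$, so that
$\Gamma=\Gamma_{z_1,b_1}$ for some $b_1$. For $(z,b)$ near $(z_1,b_1)$ these curves are smooth, stay in a
compact subset of the smooth locus of $\pi$, and vary continuously in the $C^\infty$ topology. After
shrinking the neighbourhood, we have with a uniform constant
\begin{align}
\min_{\xi\in\fg}\|w-\xi\|_{L^2(\Gamma_{z,b})}&\le C\,\|\db w\|_{L^2(\Gamma_{z,b})}
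&&\text{for } w\in W^{1,2}(\Gamma_{z,b},T),\label{eq:poinc}\\
|Q \bmod I_z|&\le C\,\|Q\|_{L^2(\Gamma_{z,b})}&&\text{for } Q\in P_d .\label{eq:restr}
\end{align}
Indeed, \eqref{eq:restr} follows from \eqref{eq:ESZ} by continuity. If \eqref{eq:poinc} failed, there would
be sections $w_i$ of norm one on curves converging to $\Gamma$, orthogonal to $\fg$ and with
$\|\db w_i\|\to0$. By the elliptic estimate and Rellich's theorem, a subsequence would converge to a nonzero
holomorphic section of $T|_\Gamma$ orthogonal to $\fg$. This contradicts \eqref{eq:ESZ}.

\emph{Step 2: choosing a curve.} Write $W=\partial_t+w$. By elliptic regularity, $w$ is locally of class
$W^{1,2}$. By Crofton's formula, the average of the currents $[\Gamma_{z,b}]$ over all $b$, for the
unitarily invariant probability measure, is $e_1\cdots e_{n-1}\,\omega_{\FS}^{n-1}\wedge[X_z]$. The $b$ in our
fixed neighbourhood of $b_1$ form a set of positive measure, and $\omega^n\le C\,\Omega_z$ on the region swept
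out by their curves. By Fubini's theorem there is such a $b$ for which $w|_{\Gamma_{z,b}}\in W^{1,2}$ and
\[
\|\db w\|^2_{L^2(\Gamma_{z,b})}\le C\int_{X_z^{\reg}}|\db W|^2_\omega\,\Omega_z .
\]
For this $b$, let $\xi\in\fg$ attain the minimum in \eqref{eq:poinc}.

\emph{Step 3: the tangent vector.} Let $\zeta\in\operatorname{Hom}(I_z,P_d/I_z)$ be the tangent vector of
$t\mapsto I_{z(t)}$. If $Q(t)\in I_{z(t)}$ is holomorphic in $t$, then $\zeta(Q(0))=Q'(0)$. The vector $W$ is
tangent to the total space, on which $Q(t)$ vanishes. Hence $\zeta(Q)=-dQ(w)$ on $X_z^{\reg}$ for all $Q\in I_z$.
In the same way, the tangent vector $\zeta_\xi$ of the orbit of $I_z$ under the flow of $\xi$ satisfies
$\zeta_\xi(Q)=-dQ(\xi)$. By \eqref{eq:restr} and \eqref{eq:poinc},
\[
|\zeta-\zeta_\xi|^2\le C\,\|w-\xi\|^2_{L^2(\Gamma_{z,b})}\le C\int_{X_z^{\reg}}|\db W|^2_\omega\,\Omega_z .
\]
Near $I_{z_1}$, the map $f\circ q$ is the restriction of a holomorphic map $\tilde f$ on the Grassmannian.
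Since $f\circ q$ is $G$-invariant, $d\tilde f(\zeta_\xi)=0$. The derivative to be estimated is therefore
$d\tilde f(\zeta-\zeta_\xi)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}\,(2)}
Fix $m_0\in M$, and take the neighbourhood $U$ small enough to admit a holomorphic embedding $f:U\to\CC^k$.
Let $B,C_0,U_0,\delta_0$ be as in Corollary \ref{cor:gauge}, and let $C_1$ be as in Lemma \ref{lem:KS}. Put
$c=e^{-C_0}/C_1$. We show that $\mu-c|f|^2$ is psh on $U_0$.

Let $S\to Z$ be a smooth algebraic curve, and let $\Delta\subset S$ be a small disc whose closure lies over
$U_0$. We regard $\mu$ and $f$ as functions on $\overline\Delta$, and write $\mathrm{av}_\rho$ for the mean
over the circle $|t|=\rho$. Fix $\rho<1$ and $0<\delta<\delta_0/2$. Let $H$ be the harmonic extension of
$(\mu+\delta)|_{\partial\Delta}$, so that $H<\mu_0+\delta_0$. Let $\Phi$ and $e$ be given by Lemma
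\ref{lem:disc}, and put $l(t)=\cL(\Phi_t)$.

Let $|t|<\rho$ and $t\notin F$. Since $\cD(\Phi_t)<\mu_0+\delta_0$, Corollary \ref{cor:gauge} gives $g\in G$ with
\[
gz(t)\in B,\qquad \frac{e^{-\Phi_t}}{\int_{X_t}e^{-\Phi_t}}\ge e^{-C_0}\,\Omega_{gz(t)} .
\]
The element $g$ depends on $t$, but we use it only at this point. Apply Proposition \ref{prop:curv} with
$\omega'$ the Fubini--Study form of the basis $gz(t)$. Then apply Lemma \ref{lem:KS} to the resulting lift and
to the translated germ $t'\mapsto gz(t')$. This germ defines the same family and the same map to $M$. We get
\[
l_{t\bar t}\ \ge\ e^{-C_0}\int_{X_t^{\reg}}|\db W|^2_{\omega'}\,\Omega_{gz(t)}\ \ge\ c\,|f'(t)|^2 .
\]
Hence the continuous function $l-e-c|f|^2$ is subharmonic on $\{|t|<\rho\}$. It follows that
\begin{align*}
\mu(0)-c|f(0)|^2&\le l(0)-e(0)-c|f(0)|^2+\delta\\
&\le\mathrm{av}_\rho\big(l-e-c|f|^2\big)+\delta\\
&\le\mathrm{av}_\rho\big(H-c|f|^2\big)+2\delta
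=\mathrm{av}_1\,\mu-c\,\mathrm{av}_\rho|f|^2+3\delta .
\end{align*}
Let $\delta\to0$ and $\rho\to1$. We conclude that $\mu-c|f|^2$ is subharmonic on the part of $S$ lying over $U_0$.

Now let $M'$ be an irreducible component of $M$. Since $q$ is surjective, there is a smooth affine variety $S'$
with a morphism to $Z$ which induces an \'etale map $S'\to M'$. After shrinking, $S'$ also has an \'etale map to an
affine space. The preimages of affine lines are smooth algebraic curves. So, over $U_0$, the continuous function
$\mu-c|f|^2$ is subharmonic on all lines in local coordinates on $S'$, and is therefore psh. Thus $\mu-c|f|^2$ is
psh on $U_0$ outside a nowhere dense analytic subset. By Lemma \ref{lem:ext} it is psh on $U_0$. Since $m_0$ was
arbitrary and $M$ is compact, the theorem follows. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) holds because continuous psh functions restrict to continuous psh functions. In (2), let $\Phi$ be the
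family of normalized K\"ahler--Einstein metrics. Then $\mu\circ\varphi=-\cE(\Phi_t)$, so
$\varphi^*\omega_{\WP}=-\pi_*(dd^c\Phi)^{n+1}$. This is the Weil--Petersson form by \cite[Theorem 7.9]{FS90}. For
(3), the local potentials of $h$ are continuous and strictly psh. Richberg's theorem \cite{Ric68} then gives a
smooth strictly positive metric on $\Lambda_{\CM}$, and Grauert's criterion \cite{Gra62} shows that $\Lambda_{\CM}$
is ample. Only Definition \ref{def:kahler} is used here, so no K\"ahler form on $M$ is needed in advance.
\end{proof}

\section{Appendix: a uniform integrability lemma}

We prove Lemma \ref{lem:int}. Toroidalization and inversion of adjunction were used in \cite[\S7]{LWX18} to prove
that the total mass of $\Omega_z$ is continuous. We adapt that idea to get a bound with a higher exponent.

\begin{proof}[Proof of Lemma \ref{lem:int}]
Choose a rational $\ep>0$ such that $(X_{z_0},2\ep R|_{X_{z_0}})$ is klt. The same then holds for all $z$ in a
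Zariski neighbourhood of $z_0$. The integral in question is lower semicontinuous in $z$, being the supremum of the
integrals of continuous truncations supported in $\{J>0\}$. So it suffices to bound it on a dense subset of a
neighbourhood of $z_0$. We may treat each irreducible component of the base separately, and replace it by a proper
modification.

By weak toroidalization \cite{AK00}, \cite[Theorem 1.1]{ADK13}, there are a smooth modification $S$ of the base and
a smooth modification $\nu:Y\to\cX_S$ of the induced family, with simple normal crossing divisors $\Sigma_S$ and
$\Sigma_Y=\sum D_i$, satisfying the following. The map $(Y,\Sigma_Y)\to(S,\Sigma_S)$ is toroidal, the preimage
$\nu^{-1}(R)$ is contained in $\Sigma_Y$, and $\nu$ is an open embedding outside $\Sigma_Y$. Write
\[
K_Y+\Sigma_Y=\nu^*\big(K_{\cX_S}+\pi^*\Sigma_S+\ep R\big)+\sum b_iD_i .
\]
By inversion of adjunction, $(\cX_S,\pi^*\Sigma_S+2\ep R)$ is log canonical; see \cite[\S4.4]{Kol23}. Therefore
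\begin{equation}\label{eq:b}
b_i\ge\ep\operatorname{ord}_{D_i}(\nu^*R)\ge0 .
\end{equation}

Let $d=\dim S$. Near a point of $Y$ there are analytic coordinates $y_1,\dots,y_{n+d}$ on $Y$ and $t_1,\dots,t_d$ on
$S$ in which the map is monomial:
\[
t_j=\prod_iy_i^{a_{ji}},\qquad\operatorname{rank}(a_{ji})=d .
\]
Here $D_i=\{y_i=0\}$ for $i\le k$ are the components of $\Sigma_Y$ through the point, and the $y_i$ with $i>k$ take
values near $1$. In the same way, each $t_j$ either defines a component of $\Sigma_S$ or takes values near $1$. On a
fibre over $S\setminus\Sigma_S$, the measure $\nu^*(J^{-\ep}\Omega_z)$ is bounded by a constant times
\begin{equation}\label{eq:meas}
\prod_{i\le k}|y_i|^{2b_i}\ \left|\frac{d\log y_1\wedge\dots\wedge d\log y_{n+d}}
{d\log t_1\wedge\dots\wedge d\log t_d}\right|^2 .
\end{equation}

Let $I=\{i\le k:b_i=0\}$. We claim that the columns of $(a_{ji})$ indexed by $I$ are linearly independent. Take a
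general point $y$ of $\bigcap_{i\in I}D_i$ in the chart. It lies on no other $D_i$, so $\nu(y)\notin R$ by
\eqref{eq:b}. Hence $\pi$ is smooth at $\nu(y)$; let $x_1,\dots,x_n$ be fibre coordinates there. The form
$\bigwedge d\log t_j\wedge\bigwedge dx_a$ generates $K_{\cX_S}+\pi^*\Sigma_S$ at $\nu(y)$. Since $b_i=0$ for $i\in I$,
its pull-back generates $K_Y+\Sigma_Y$ at $y$. So the forms $d\log t_j$ and $dx_a$ pull back to a basis of
$\Omega^1_Y(\log\Sigma_Y)$ at $y$, and their residues along the $D_i$, $i\in I$, span $\CC^I$. The residues of $dx_a$
vanish, and those of $d\log t_j$ are the $a_{ji}$. This proves the claim.

Enlarge $I$ to a set $I'$ of $d$ indices for which the minor $a'$ of $(a_{ji})$ is invertible. On each fibre, the
projection to the coordinates $(y_i)_{i\notin I'}$ is at most $|\det a'|$-to-one, and the second factor in
\eqref{eq:meas} is a constant times $\prod_{i\notin I'}|d\log y_i|^2$. The integral of \eqref{eq:meas} over the fibre,
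within the chart, is therefore at most
\[
C\prod_{i\le k,\ i\notin I'}\ \int_{|y_i|<1}|y_i|^{2b_i-2}\,\sqrt{-1}\,dy_i\wedge d\bar y_i .
\]
This is independent of $t$, and it is finite because $b_i>0$ for every index that occurs. Finitely many charts cover
the preimage in $Y$ of a compact neighbourhood of $z_0$, and the lemma follows.
\end{proof}

\end{document}
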